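\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmmain}{Theorem~\ref{main}}
\newtheorem*{thmdist}{Theorem~\ref{distortion}}
\newtheorem*{thmell}{Theorem~\ref{elliptic}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Lip}{\mathsf{Lip}}
\newcommand{\size}{\mathsf{size}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\ad}{\mathsf{ad}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{Holonomies and Lipschitz maps to simply connected spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a homotopy class of maps to a finite simply connected complex $Y$, we determine its least Lipschitz constant, up to a subpolynomial factor, from a flat connection with values in the free Lie model of $Y$. No formality assumption is made. It follows that the distortion of a class $\alpha\in\pi_n(Y)$ of infinite order is $t^{n+\ell-1+o(1)}$, where $\ell$ is the bracket length of $\alpha$ in that model. In particular, Gromov's distortion conjecture holds at the level of exponents. We also prove that a closed simply connected $n$-manifold is elliptic in Gromov's sense if and only if its real cohomology algebra embeds in $\Lambda^*\R^n$. Thus elliptic manifolds need not be formal.
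\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about a question that goes back to Gromov \cite{G1,G2,G3}. Let $Y$ be a compact simply connected Riemannian manifold or simplicial complex, and fix a homotopy class of maps to $Y$. How small can the Lipschitz constant of a map in this class be? For formal $Y$, nearly optimal maps were constructed by Berdnikov and Manin \cite{BM} and by Berdnikov, Guth and Manin \cite{BGM}. Their constructions use self-maps of $Y$ that multiply $H_k(Y;\R)$ by $q^k$ for every $k$. Such maps exist only when $Y$ is formal. Here we treat all simply connected $Y$.

The shape of the answer is already visible for $Y=S^2$. Consider the free graded Lie algebra on one generator $x$ of degree one. A map $f\colon S^3\to S^2$ yields a flat connection
\[ a\otimes x+b\otimes[x,x], \]
where $a$ is the pullback of the area form and $b$ is a $3$-form. Its holonomy is a multiple of $[x,x]$, and the coefficient is essentially the Hopf invariant $j$ of $f$. The connection is homotopic to a multiple of $j\,\vol\otimes[x,x]$. A $t$-Lipschitz map enlarges $3$-forms by at most $t^3$, which suggests that one needs $t\sim j^{1/3}$. The correct value is $t\sim j^{1/4}$. Thus the coefficient of a bracket should be allowed one more power of $t$ than its degree as a form predicts.

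To say this for general $Y$ we use the point of view of Arias Abad and Sch\"atz \cite{AS}. They regard a Sullivan model as a flat connection with values in an $L_\infty$-algebra, push it into the strictification, which is free as a graded Lie algebra, and compute its holonomies there by Chen's iterated integrals \cite{Chen}. We work with the minimal model $(\LL,\partial)$ of the strictification. What freeness provides is a notion of bracket length. A map $f\colon X\to Y$ gives a flat connection on $X$ with values in $\LL$. We let $\size(f)$ be the least $t$ for which this connection can be deformed so that every $k$-form multiplying a bracket of length $m$ is bounded by $t^{k+m-1}$; see Definition~\ref{def:size}.

\begin{thmmain}
Let $X$ and $Y$ be finite complexes, with $Y$ simply connected. There is a constant $C$ with the following property. If $f\colon X\to Y$ is a Lipschitz map and $t=\size(f)$, then $t\le C(\Lip(f)+1)$, and $f$ is homotopic to a map with Lipschitz constant at most $t\exp\big(C(\log\log t)^2\big)$.
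\end{thmmain}

The proof compares $Y$ with the formal space $Y_0$ that has the same cohomology. After rescaling by a factor $s$, the differentials of the two Lie models differ by $O(1/s)$. The spaces $Y$ and $Y_0$ need not be related by any useful map. However, parallel transport turns a flat connection on a cube for one differential into a nearby flat connection for the other. We can therefore use the results of \cite{BGM} for $Y_0$, one cell at a time, to pass from the scale $s$ to a scale $s^{1-c}$. After $O(\log\log s)$ repetitions, Manin's shadowing principle \cite{M} produces a map.

Our motivation comes from two problems of Gromov. The first concerns the \emph{distortion} of a class $\alpha\in\pi_n(Y)$ of infinite order,
\[ D_\alpha(t):=\max\{j : j\alpha \text{ has a $t$-Lipschitz representative } S^n\to Y\}. \]
Gromov \cite{G3} conjectured that $D_\alpha(t)$ grows at least like $t^{n+1}$ whenever the rational Hurewicz image of $\alpha$ vanishes. This was proved for symmetric spaces in \cite{M} and for scalable spaces in \cite{BM}. For formal spaces it holds up to a power of $\log t$ by \cite{BGM}. Some loss is unavoidable, since \cite{BM} contains a formal example with distortion $o(t^{n+1})$. For general $Y$ it was, as far as we know, open whether such a class grows faster than $t^n$ at all. Let $\ell(\alpha)$ be the largest $\ell$ such that $\alpha$ is represented by a cycle of $\LL$ made of brackets of length at least $\ell$.

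\begin{thmdist}
Let $Y$ be a finite simply connected complex and let $\alpha\in\pi_n(Y)$ have infinite order. There is a constant $C$ such that, for all large $t$,
\[ t^{\,n+\ell(\alpha)-1}\exp\big(-C(\log\log t)^2\big)\le D_\alpha(t)\le C\,t^{\,n+\ell(\alpha)-1}. \]
If the rational Hurewicz image of $\alpha$ vanishes, then $D_\alpha(t)\ge t^{\,n+1-o(1)}$.
\end{thmdist}

The upper bound is a form of Gromov's estimate \cite{G2}; for estimates by iterated integrals see also \cite{E}. The lower bound is the new part.

The second problem asks which closed oriented $n$-manifolds $M$ are \emph{elliptic} \cite[Chapter 2]{G2}, that is, receive a Lipschitz map $f\colon\R^n\to M$ with
\[ \limsup_{R\to\infty}R^{-n}\int_{B_R}f^*\vol>0. \]
It is shown in \cite{BGM} that the cohomology algebra of an elliptic manifold embeds in $\Lambda^*\R^n$, and that this condition suffices if $M$ is simply connected and formal. Whether a non-formal simply connected manifold can be elliptic is left open there; see also \cite{MP}.

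\begin{thmell}
A closed simply connected $n$-manifold $M$ is elliptic if and only if there is an injective homomorphism of graded algebras $H^*(M;\R)\to\Lambda^*\R^n$.
\end{thmell}

In this theorem no subpolynomial loss can be afforded. We confine the loss to thin walls and then remove it by corrugating the walls. Example~\ref{example} is an elliptic $7$-manifold that is not formal and receives no map of nonzero degree from a torus.

Sections 2 and 3 fix notation and state the results that we quote. Section 4 proves the main theorem, and Section 5 contains the two applications. The corrugation is constructed in the appendix.

\section{The strict model}

\subsection{Basic definitions}

Throughout, $Y$ is a finite simply connected simplicial complex or a compact simply connected Riemannian manifold. Lie algebras are real and homologically graded. We write $C^*(\LL,\partial)$ for the Chevalley--Eilenberg cochain algebra and $\Omega(Y)$ for the algebra of forms specified in Section~\ref{generalities}. The following facts can be found in \cite[Sections 22 and 24]{FHT}.

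\begin{theorem}[Quillen \cite{Q}, Sullivan \cite{S}]\label{model}
There are a differential graded Lie algebra $(\LL,\partial)$, defined over $\mathbb{Q}$, and a quasi-isomorphism $C^*(\LL,\partial)\to\Omega(Y)$ such that:
\begin{enumerate}
\item $\LL$ is free on $W=\bigoplus_{e\ge1}W_e$, where $W_e=H_{e+1}(Y;\R)$, and $\partial W\subset[\LL,\LL]$.
\item $H_{k-1}(\LL,\partial)\cong\pi_k(Y)\otimes\R$, compatibly with the rational structures. The Hurewicz map sends a cycle to its component in $W$.
\item A self-map of $Y$ acts on $\pi_*(Y)\otimes\R$ through an endomorphism of $(\LL,\partial)$ whose linear part $W\to W$ is the induced map on homology.
\end{enumerate}
The pair $(\LL,\partial)$ is unique up to isomorphism.
\end{theorem}

\begin{definition}
Let $\LL_{e,m}$ be the span of the brackets of $m$ elements of $W$ that have total degree $e$. We call $m$ the \emph{length} and $e+m$ the \emph{weight}. The space $\LL_{e,m}$ is finite-dimensional, and it vanishes for $m>e$. We fix a norm on it.
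\end{definition}

\subsection{Rescaling the differential}

Write $\partial=\partial_2+\partial_3+\cdots$, where the derivation $\partial_j$ sends $W$ to brackets of length $j$. Then $\partial_j$ raises the weight by $j-2$.

\begin{definition}
For $s>0$, let $\rho_s$ be the automorphism of the graded Lie algebra $\LL$ that multiplies $\LL_{e,m}$ by $s^{e+m}$. For $s\ge1$ put
\[ \partial^s:=\rho_s^{-1}\partial\rho_s=\partial_2+s^{-1}\partial_3+s^{-2}\partial_4+\cdots, \qquad \partial^\infty:=\partial_2. \]
The letter $\delta$ will denote any of the differentials $\partial^s$, $1\le s\le\infty$.
\end{definition}

All these differentials raise the length, and they are uniformly bounded in each degree.

\begin{remark}
The map $\partial_2$ is dual to the cup product of $Y$, and $(\LL,\partial_2)$ is the model of a formal finite simply connected complex $Y_0$ with the same rational cohomology. Theorem~\ref{model} applies to $Y_0$ and $(\LL,\partial_2)$ as well. The homology of $(\LL,\partial_2)$ is graded by length. Viewing $Y$ as a perturbation of $Y_0$ is an idea of Halperin and Stasheff \cite{HS}.
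\end{remark}

\section{Bounded flat connections}

\subsection{Generalities about bounded connections}\label{generalities}

A \emph{box complex} is a finite complex of rectangular Euclidean boxes glued by isometries of faces. Every finite simplicial complex is bi-Lipschitz to a complex of unit cubes. We put $I=[0,1]$ and identify $S^k$ with $\partial I^{k+1}$ when convenient.

As in \cite{BM}, $\Omega(X)$ is Whitney's algebra of bounded measurable forms with bounded differential \cite{Wh}. These forms compute the real cohomology, satisfy Stokes' formula, and can be restricted to faces and pulled back along Lipschitz maps. We write $|\beta|$ for the essential supremum of the comass. A $k$-form satisfies $|f^*\beta|\le\Lip(f)^k|\beta|$, where the Lipschitz constant is measured cell by cell.

Unless stated otherwise, $C$ denotes a constant that depends only on $Y$, on the models chosen and on the dimension of the domain. Its value may change from line to line. For $s\ge16$ we write
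\[ E(s):=\exp\big(C(\log\log s)^2\big), \]
with the same convention for $C$.

\begin{definition}
A \emph{connection} on $X$ is an element $\omega=\sum\omega_{e,m}$ with $\omega_{e,m}\in\Omega^{e+1}(X)\otimes\LL_{e,m}$. We put $\omega_m:=\sum_e\omega_{e,m}$. The \emph{$\delta$-curvature} of $\omega$ is
\[ F=d\omega+\delta\omega+\tfrac12[\omega,\omega], \]
and $\omega$ is \emph{$\delta$-flat} if $F=0$. ``Flat'' means $\partial$-flat.

A \emph{homotopy of length $T$} is a $\delta$-flat connection on $X\times[0,T]$, with the product metric. It is \emph{relative to} $A\subset X$ if its restriction to $A\times[0,T]$ is pulled back from $A$.
\end{definition}

Every curvature satisfies the Bianchi identity $dF+\delta F+[\omega,F]=0$. The forms in a connection have degree at least two, so a connection vanishes on cells of dimension at most one. On a complex of dimension $N$ it only involves lengths $m\le N-1$.

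\begin{definition}
For $s>0$, let $\|\omega\|_s$ be the least $a\ge0$ such that
\[ |\omega_{e,m}|\le a^{e+1}s^{m-1}\quad\text{for all } e,m. \]
\end{definition}

The number $\|\omega\|_1$ is the dilatation of \cite{M}.

\begin{remark}\label{norms}
The following properties are immediate.
\begin{enumerate}
\item $\|f^*\omega\|_s\le\Lip(f)\,\|\omega\|_s$.
\item $\|\omega\|_s$ is non-increasing in $s$, and $\|\omega\|_1\le s\|\omega\|_s$ for $s\ge1$.
\item $\|\rho_t\omega\|_{ts}=t\|\omega\|_s$. Also, $\omega$ is flat if and only if $\rho_s^{-1}\omega$ is $\partial^s$-flat.
\item $\|\omega\|_t\le t$ means that $|\omega_{e,m}|\le t^{e+m}$ for all $e,m$.
\end{enumerate}
\end{remark}

\begin{lemma}\label{extension}
Let $X$ be a box complex with all sides at least $T$, and let $B$ be a subcomplex. Let $\omega$ be a $\delta$-flat connection on $X$, and let $H$ be a homotopy of length $T$ on $B$ that starts at $\omega|_B$. Then $H$ extends to a homotopy $\tilde H$ on $X$ that starts at $\omega$ and satisfies $\|\tilde H\|_s\le C\max(\|\omega\|_s,\|H\|_s)$ for all $s$.
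\end{lemma}

\begin{proof}
Subdivide $X$ into boxes with sides in $[T,2T]$. Radial projections in the cells, taken in order of decreasing dimension, give a $C$-Lipschitz retraction of $X\times[0,T]$ onto $X\times\{0\}\cup B\times[0,T]$. Pull back along it.
\end{proof}

\subsection{Compatibility with Lipschitz maps}

A $\delta$-flat connection on $X$ is the same as a morphism $C^*(\LL,\delta)\to\Omega(X)$. In particular, Theorem~\ref{model} provides a flat connection $\omega_Y$ on $Y$ and a $\partial_2$-flat connection $\omega_{Y_0}$ on $Y_0$. Since $C^*(\LL,\delta)$ is a Sullivan algebra, our notion of homotopy is the usual one.

Let $k\ge2$, and let $\vol$ be a volume form of mass one on $S^k$. The assignment $z\mapsto\vol\otimes z$ identifies $H_{k-1}(\LL,\delta)$ with the set of homotopy classes of $\delta$-flat connections on $S^k$. We speak of the \emph{class} of a connection. Classes add under pullback by a pinch map $S^k\to S^k\vee S^k$. The isomorphism in Theorem~\ref{model} sends $f\colon S^k\to Y$ to the class of $f^*\omega_Y$.

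We use two results from quantitative topology. The first is the shadowing principle.

\begin{theorem}[Manin \cite{M}; see \cite{BM} for Whitney's forms]\label{shadow}
Let $X$ be a finite complex and $f\colon X\to Y$ a Lipschitz map. Let $\omega$ be a flat connection homotopic to $f^*\omega_Y$, with $\|\omega\|_1\le t$ for some $t\ge1$. Then $f$ is homotopic to a $Ct$-Lipschitz map $g$, and there is a homotopy $H$ of length $1/t$ from $\omega$ to $g^*\omega_Y$ with $\|H\|_1\le Ct$. Here $C$ also depends on $X$.
\end{theorem}

\begin{remark}
The references state this for the minimal Sullivan model $\mathcal M$ of $Y$. The two formulations are equivalent because $C^*(\LL,\partial)\cong\mathcal M\otimes\Lambda(U\oplus dU)$ for some $U$ \cite[Theorem 14.9]{FHT}. An isomorphism of free graded algebras changes dilatations by a bounded factor, and on $U$ one interpolates linearly.
\end{remark}

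\begin{theorem}[Berdnikov--Guth--Manin \cite{BGM}]\label{BGM}
Let $Y_0$ be a formal finite simply connected complex.
\begin{enumerate}
\item There are integers $q_0\ge1$ and $p\ge2$ such that, for every $q=q_0p^j$ with $j\ge1$, some $Cq(\log q)^C$-Lipschitz map $r_q\colon Y_0\to Y_0$ multiplies each $H_k(Y_0;\R)$ by $q^k$.
\item For $t\ge2$, every nullhomotopic $t$-Lipschitz map $\partial I^k\to Y_0$ extends to a $Ct(\log t)^C$-Lipschitz map on $I^k$.
\end{enumerate}
\end{theorem}

\section{Parallel transport}

\subsection{Iterated integrals}

Let $\tau$ be the last coordinate of $X\times I$. We regard forms on $X$ as forms on $X\times I$ by pullback, and we call a form \emph{horizontal} if it does not involve $d\tau$. The operator
\[ K\beta:=\int_0^\tau\iota_{\partial/\partial\tau}\beta \]
takes values in horizontal forms and annihilates them. It satisfies $|K\beta|\le|\beta|$ and $dK\beta+Kd\beta=\beta-\beta|_{\tau=0}$.

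The next lemma corrects a nearly flat connection by parallel transport in the adjoint representation. It is important that no derivatives enter the estimate, apart from the curvature.

\begin{lemma}\label{transport}
Let $\Xi$ be a connection on $X\times I$ with $\delta$-curvature $F$, and let $\omega$ be a $\delta$-flat connection on $X$. Put $\zeta_0:=\omega-\Xi|_{\tau=0}$ and
\[ \zeta:=\sum_{j\ge0}(-K\circ\ad_\Xi)^j(\zeta_0-KF). \]
Then $H:=\Xi+\zeta$ is a $\delta$-flat homotopy that starts at $\omega$. Moreover:
\begin{enumerate}
\item $|\zeta|\le C(1+|\Xi|)^C(|\zeta_0|+|F|)$.
\item If $\zeta_0$ and $F$ vanish in lengths at most $m$, then so does $\zeta$.
\item If $\Xi|_{A\times I}$ is pulled back from $A$, then $H$ is relative to $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sum is finite because $\ad_\Xi$ raises the length. This gives (1) and (2). In the situation of (3), the forms $\Xi$ and $F$ are horizontal over $A$, so that $\zeta=\zeta_0$ there.

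The form $\zeta$ is horizontal, equals $\zeta_0$ at $\tau=0$, and satisfies $\zeta=\zeta_0-KF-K[\Xi,\zeta]$. The curvature of $H$ is
\[ F'=F+d\zeta+\delta\zeta+[\Xi,\zeta]+\tfrac12[\zeta,\zeta]. \]
Hence $KF'=KF+(\zeta-\zeta_0)+K[\Xi,\zeta]=0$. Also $F'|_{\tau=0}=0$, because $\omega$ is $\delta$-flat. The Bianchi identity now gives
\[ F'=KdF'=-K(\delta F'+[H,F']). \]
The operator on the right raises the length, so $F'=0$.
\end{proof}

\subsection{Holonomies of spheres}

We now estimate the holonomy of a sphere, in the form of a cycle that represents its class.

\begin{lemma}\label{holonomy}
Let $k\ge2$, $t\ge1$ and $\delta\in\{\partial,\partial_2\}$. Let $\omega$ be a $\delta$-flat connection on $S^k$ with $\|\omega\|_t\le t$.
\begin{enumerate}
\item The class of $\omega$ contains a cycle $z$ whose component of length $m$ satisfies $|z_m|\le Ct^{k-1+m}$ for every $m$.
\item If $\delta=\partial_2$ and the class vanishes, then $\omega$ extends to a $\partial_2$-flat connection $H$ on $I^{k+1}$ with $|H_{e,m}|\le Ct^{e+m}$.
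\end{enumerate}
\end{lemma}

\begin{proof}
After applying $\rho_t^{-1}$ we may assume that $t=1$, provided that we allow every $\delta=\partial^s$ and obtain constants independent of $s$.

Suppose that $\omega_j=\vol\otimes z_j$ for all $j<m$. Since $\vol\wedge\vol=0$, flatness shows that $d\omega_m$ is the product of $\vol$ with a constant element of $\LL$. By Stokes' formula this element is zero. Thus $\omega_m=\vol\otimes z_m+d\xi$, where $z_m=\int\omega_m$. By the Poincar\'e lemma with bounds on $S^k$, we can choose $\xi$ of length $m$ with $|\xi|\le C|\omega_m|$.

The curvature of $\Xi:=\omega-d(\tau\xi)$ is bounded and vanishes in lengths at most $m$. Lemma~\ref{transport} gives a bounded homotopy from $\omega$ to a connection whose components are $\vol\otimes z_j$ for all $j\le m$. After at most $k-1$ steps we reach $\vol\otimes z$ with $|z|\le C$, and flatness says that $\delta z=0$. This proves (1).

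For (2), write $z=\partial_2y$ with $|y|\le C$, and fix a $k$-form $\eta$ on $I^{k+1}$ that extends $\vol$. For a suitable sign, $\pm(d+\partial_2)(\eta\otimes y)$ extends $\vol\otimes z$. It is $\partial_2$-flat because $2k>k+1$. Attach the homotopy from $\omega$ to $\vol\otimes z$ as a collar.
\end{proof}

\subsection{The formal case}

We translate Theorem~\ref{BGM} into a relative statement about connections. In this subsection, $u\lessapprox v$ means $u\le C(\log t)^Cv$, and $t\ge3$.

\begin{lemma}\label{bubble}
Let $k\ge2$, and let $z\in H_{k-1}(\LL,\partial_2)$ satisfy $|z_m|\le t^{k-1+m}$ for all $m$. Then $z$ is the class of a $\partial_2$-flat connection $\omega$ on $S^k$ with $\|\omega\|_1\lessapprox t$.
\end{lemma}

\begin{proof}
We use descending induction on the least length $m$ that occurs in $z$. Put $w:=k-1+m$. Fix Lipschitz maps $f_i\colon S^k\to Y_0$ whose classes form a basis of the part of length $m$ of $H_{k-1}(\LL,\partial_2)$, and write $z_m=\sum c_i[f_i]$.

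By Theorem~\ref{model}(3), the class of $r_q\circ f_i$ is $q^w[f_i]$ plus terms of greater length. Expanding in base $p^w$, we write $c_i$ as the sum of a bounded real number and $O(\log t)$ terms $\pm q^w$, with $q=q_0p^j\le Ct$. For each term $\pm q^w$ take the connection $(r_q\circ f_i)^*\omega_{Y_0}$, reflected if the sign is negative. For the bounded remainder take a connection $\vol\otimes z'$ with $z'$ bounded.

Add all these connections by means of a pinch map with Lipschitz constant $O(\log t)$. The result $\omega'$ satisfies $\|\omega'\|_1\lessapprox t$, and its class agrees with $z$ in lengths at most $m$. By Lemma~\ref{holonomy}(1), the difference of the two classes satisfies the hypothesis of the present lemma for some $t'\lessapprox t$. Realize the difference by induction and add it to $\omega'$.
\end{proof}

\begin{proposition}\label{formal}
Let $\omega$ be a $\partial_2$-flat connection on $I^k$ such that $|\omega_{e,m}|\le t^{e+m}$ on $I^k$ and $|\omega_{e,m}|\le t^{e+1}$ on $\partial I^k$. Then there is a $\partial_2$-flat homotopy $H$ of length one, relative to $\partial I^k$, from $\omega$ to a connection $\omega'$, with
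\[ |\omega'_{e,m}|\lessapprox t^{e+1}\qquad\text{and}\qquad |H_{e,m}|\lessapprox t^{e+m}. \]
\end{proposition}

\begin{proof}
We may assume that $k\ge2$. The restriction of $\omega$ to $\partial I^k$ is homotopic to zero. Theorem~\ref{shadow} for $Y_0$ joins it, by a homotopy of dilatation at most $Ct$, to $g^*\omega_{Y_0}$ for a nullhomotopic $Ct$-Lipschitz map $g$. Extend $g$ by Theorem~\ref{BGM}(2), and attach the homotopy, stretched to length one, as a collar. This gives a $\partial_2$-flat connection $\omega''$ on $I^k$ with the same boundary values as $\omega$ and with $\|\omega''\|_1\lessapprox t$.

Consider the connection on $\partial(I^k\times I)$ that equals $\omega$ on the bottom, equals $\omega''$ on the top, and is pulled back from $\partial I^k$ on the sides. By Lemmas~\ref{holonomy}(1) and~\ref{bubble}, the negative of its class is represented by a connection of dilatation $\lessapprox t$. Add this connection to $\omega''$ using a pinch map $I^k\to I^k\vee S^k$ that fixes the boundary, and call the result $\omega'$. The sphere formed in the same way from $\omega$ and $\omega'$ has class zero. Lemma~\ref{holonomy}(2), applied with some $t'\lessapprox t$, provides $H$.
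\end{proof}

\subsection{Change of scale}

We return to the differential $\partial$. In the next lemma, $u\lessapprox v$ means $u\le C(\log s)^Cv$.

\begin{lemma}\label{step}
Let $X$ be a box complex of dimension at most $N$, $N\ge2$, with all sides in $[1,2]$, and let $A$ be a subcomplex. Let $s\ge4^N$ and $\lambda:=s^{1/N}$. Suppose that $\omega$ is a $\partial^s$-flat connection with $\|\omega\|_1\le1$ and $\|\omega|_A\|_{1/\lambda}\le1$. Then there is a $\partial^s$-flat homotopy $H$ of length one, relative to $A$, from $\omega$ to a connection $\omega'$, with
\[ \|H\|_1\lessapprox1\qquad\text{and}\qquad\|\omega'\|_{1/\lambda}\lessapprox1. \]
\end{lemma}

\begin{proof}
We proceed by skeleta. Assume that $|\omega|\lessapprox1$ on $X$ and that
\begin{equation}\label{good}
|\omega_m|\lessapprox\lambda^{1-m}\quad\text{for all } m
\end{equation}
on $A$ and on the $(k-1)$-skeleton. Since $m<N$, we have $1/s\le\lambda^{1-m}$. Hence condition \eqref{good} is not affected by errors of size $\lessapprox1/s$.

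Let $Q$ be a $k$-cell that is not in $A$, and identify it with $I^k$. Pull $\omega|_Q$ back along the linear contraction of $Q$ to a vertex. This gives a $\partial^s$-flat homotopy $\Xi$ from $0$ to $\omega|_Q$. Its $\partial_2$-curvature is $(\partial_2-\partial^s)\Xi$, which has size $\lessapprox1/s$. Apply Lemma~\ref{transport} with $\delta=\partial_2$ and initial value $0$, and restrict to $\tau=1$. We obtain a $\partial_2$-flat connection $\omega^\circ$ on $Q$ with
\[ |\omega^\circ-\omega|\lessapprox1/s. \]
In particular $|\omega^\circ|\lessapprox1$, and $\omega^\circ$ satisfies \eqref{good} on $\partial Q$.

It follows that $\rho_\lambda\omega^\circ$ satisfies the hypotheses of Proposition~\ref{formal} with $t=C\lambda(\log s)^C$. Apply that proposition and then $\rho_\lambda^{-1}$. The result is a $\partial_2$-flat homotopy $H^\circ$ on $Q$, relative to $\partial Q$, that starts at $\omega^\circ$, has size $\lessapprox1$, and ends at a connection satisfying \eqref{good} on all of $Q$.

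The $\partial^s$-curvature of $H^\circ$ is $(\partial^s-\partial_2)H^\circ$, again of size $\lessapprox1/s$. Apply Lemma~\ref{transport} a second time, with $\Xi=H^\circ$, $\delta=\partial^s$ and initial value $\omega|_Q$. We get a $\partial^s$-flat homotopy relative to $\partial Q$ that starts at $\omega|_Q$ and differs from $H^\circ$ by $\lessapprox1/s$. Its end therefore satisfies \eqref{good}.

Together with the constant homotopy on $A$ and on the $(k-1)$-skeleton, these homotopies define one on the union of $A$ and the $k$-skeleton. Extend it to $X$ by Lemma~\ref{extension}. This completes the inductive step. Finally, concatenate the at most $N$ homotopies and rescale the time.
\end{proof}

\begin{proposition}\label{conversion}
Let $s\ge16$ and $a>0$. Let $X$ be a box complex with all sides at least $s/a$, and let $A$ be a subcomplex. Suppose that $\omega$ is a flat connection with $\|\omega\|_s\le a$ and $\|\omega|_A\|_1\le a$. Then there is a homotopy $H$ of length $s/a$, relative to $A$, from $\omega$ to a connection $\omega'$, with
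\[ \|H\|_s\le aE(s)\qquad\text{and}\qquad\|\omega'\|_1\le aE(s). \]
\end{proposition}

\begin{proof}
Let $N:=\max(2,\dim X)$, and suppose that $s\ge4^N$. Subdivide $X$ into boxes with sides in $[s/a,2s/a]$, and multiply all lengths by $a/s$. By Remark~\ref{norms}, the connection $\rho_s^{-1}\omega$ then satisfies the hypotheses of Lemma~\ref{step}. Undoing both rescalings, we obtain a homotopy of length $s/a$, relative to $A$, from $\omega$ to a flat connection $\omega^{(1)}$ with
\[ \|\omega^{(1)}\|_{s_1}\le a_1,\qquad\text{where } s_1:=s^{1-1/N},\quad a_1:=a(\log s)^C. \]
The homotopy itself has $\|\cdot\|_s\le a_1$.

Since $a_1\ge a$ and $s_1/a_1\le s/(4a)$, the hypotheses of the proposition hold again for $(s_1,a_1)$. Repeat the construction until $s_j<4^N$. This takes $O(\log\log s)$ steps, so $a_j\le aE(s)$. By Remark~\ref{norms}(2), $\|\omega^{(j)}\|_1\le4^Na_j$. The lengths of the homotopies add up to at most $2s/a$, and each of them has $\|\cdot\|_s\le a_j$. Concatenate them and rescale the time.
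\end{proof}

\begin{definition}\label{def:size}
Let $f\colon X\to Y$ be a Lipschitz map from a finite complex. Then $\size(f)$ is the infimum of the numbers $t\ge16$ for which $f^*\omega_Y$ is homotopic to a flat connection $\omega$ with $|\omega_{e,m}|\le t^{e+m}$ for all $e,m$.
\end{definition}

The size depends only on the real homotopy class of $f$. We can now prove the main result.

\begin{theorem}\label{main}
Let $X$ and $Y$ be finite complexes, with $Y$ simply connected. There is a constant $C$ with the following property. If $f\colon X\to Y$ is a Lipschitz map and $t=\size(f)$, then $t\le C(\Lip(f)+1)$, and $f$ is homotopic to a map with Lipschitz constant at most $t\exp\big(C(\log\log t)^2\big)$.
\end{theorem}

\begin{proof}
For $s\ge1$ we have $\|f^*\omega_Y\|_s\le\Lip(f)\|\omega_Y\|_1$, which gives the first claim. For the second, we may assume that $X$ is a complex of unit cubes. Choose $\omega$ homotopic to $f^*\omega_Y$ with $\|\omega\|_{2t}\le2t$. Apply Proposition~\ref{conversion} with $s=a=2t$ and $A=\emptyset$, and then Theorem~\ref{shadow}.
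\end{proof}

\section{Flat connections on spheres and on Euclidean space}

\subsection{Distortion of homotopy classes}

\begin{definition}
Let $\alpha\in\pi_n(Y)$ have infinite order. Its \emph{length} $\ell(\alpha)$ is the largest $\ell$ such that the class of $\alpha$ in $H_{n-1}(\LL,\partial)$ contains a cycle in $\bigoplus_{m\ge\ell}\LL_{n-1,m}$.
\end{definition}

Isomorphisms preserve the lower central series, so $\ell(\alpha)$ does not depend on the choice of model. The brackets are taken in $\LL$, not in its homology: a class of length greater than one need not be a sum of Whitehead products. The relation between this filtration and iterated integrals is studied by Hain \cite{H}.

\begin{theorem}\label{distortion}
Let $Y$ be a finite simply connected complex and let $\alpha\in\pi_n(Y)$ have infinite order. There is a constant $C$ such that, for all large $t$,
\[ t^{\,n+\ell(\alpha)-1}\exp\big(-C(\log\log t)^2\big)\le D_\alpha(t)\le C\,t^{\,n+\ell(\alpha)-1}. \]
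If the rational Hurewicz image of $\alpha$ vanishes, then $D_\alpha(t)\ge t^{\,n+1-o(1)}$.
\end{theorem}

\begin{proof}
Put $\ell:=\ell(\alpha)$. There is a linear form on the cycles of degree $n-1$ that vanishes on boundaries, vanishes on cycles made of brackets of length greater than $\ell$, and takes the value $1$ on $\alpha$. Its value on a cycle $z$ depends only on $z_1,\dots,z_\ell$. If $j\alpha$ has a $t$-Lipschitz representative $f$, then Lemma~\ref{holonomy}(1), applied to $f^*\omega_Y$, gives $|j|\le Ct^{n-1+\ell}$.

Conversely, represent $\alpha$ by a cycle $z$ made of brackets of length at least $\ell$. For large $u$ put $j:=\lfloor u^{n-1+\ell}\rfloor$, and let $f$ represent $j\alpha$. Then $f^*\omega_Y$ is homotopic to $j\,\vol\otimes z$, so that $\size(f)\le Cu$. By Theorem~\ref{main}, $j\alpha$ has a $uE(u)$-Lipschitz representative. Taking $u=t/E(t)$ gives the lower bound.

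If the rational Hurewicz image vanishes, then $\ell\ge2$ by Theorem~\ref{model}(2).
\end{proof}

\begin{remark}
By the example in \cite{BM}, the factor $\exp(C(\log\log t)^2)$ cannot be replaced by a constant. We do not know whether a power of $\log t$ suffices for non-formal $Y$.
\end{remark}

\subsection{Elliptic manifolds}

From now on $Y=M$ is a closed simply connected $n$-manifold, and we fix an injective homomorphism of graded algebras $H^*(M;\R)\to\Lambda^*\R^n$. Our goal is to construct uniformly bounded flat connections of positive mean degree on arbitrarily large boxes.

\subsubsection{A polynomial connection}

The component $(\omega_M)_1$ is closed, and its class in $H^*(M;\R)\otimes W$ is the canonical element. Let $h$ be its image in $\Lambda^*\R^n\otimes W$, viewed as a connection on $\R^n$ with constant coefficients. The flatness equation of $\omega_M$ in length two, read in cohomology, gives
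\begin{equation}\label{ring}
\partial_2h+\tfrac12[h,h]=0.
\end{equation}
Thus the $\partial$-curvature of $h$ only involves lengths $m\ge3$.

\begin{lemma}\label{reference}
There is a flat connection $\cR$ on $\R^n$, with polynomial coefficients and $\cR_1=h$, that has the following property. Suppose that $r\ge1$ and $r^{1-1/n}\le s\le r$. Let $T$ be a translation by at most $r$ in a coordinate direction. Then, over $[0,r]^n$, there is a homotopy $H$ of length $s$ from $\cR$ to $T^*\cR$ with $\|H\|_s\le C$.
\end{lemma}

\begin{proof}
Let $v$ be a coordinate vector. On $\R^n\times\R$, with coordinates $(y,u)$, let $\cR^v_1$ be the pullback of $h$ along $(y,u)\mapsto y-uv$. Let $K'$ be the homotopy operator of the radial contraction in $y$. It satisfies $dK'+K'd=\mathrm{id}$ on forms of degree at least two. For $m\ge2$ define recursively
\[ \cR^v_m:=-K'\big(\partial\cR^v+\tfrac12[\cR^v,\cR^v]\big)_m. \]
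By induction and the Bianchi identity, the form to which $K'$ is applied is closed. Hence $\cR^v$ is flat.

Equation \eqref{ring} gives $\cR^v_2=0$. The operator $K'$ raises polynomial degrees by one. By induction, for $m\ge3$ the coefficients of $\cR^v_m$ are polynomials in $y$ alone, of degree at most $m-2$. The restriction of $\cR^v$ to a hyperplane $u=\text{const}$ depends neither on $u$ nor on $v$. We call it $\cR$.

Suppose that $T(x)=x+cv$ with $|c|\le r$. Let $H$ be the pullback of $\cR^v$ along
\[ (x,\tau)\mapsto(x+c\tau v/s,\;c\tau/s),\qquad 0\le\tau\le s. \]
Then $H_1=h$ and $H_2=0$. For $3\le m\le n$ we have $|H_m|\le Cr^{m-2}\cdot r/s$. This is at most $Cs^{m-1}$, because $s\ge r^{1-1/m}$.
\end{proof}

\subsubsection{Thin walls}

Proposition~\ref{conversion} loses a factor $E(s)$. On a box with one short side, this loss can be exchanged for an increase of that side. The tool is the following lemma, which is proved in Appendix~\ref{appendix}.

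\begin{lemma}\label{snake}
There is a constant $C_0=C_0(n)\ge1$ with the following property. Let $\mu\ge10$, $s>0$ and $b:=\mu^ns$. Let $G$ be a box of dimension less than $n$ with all sides at least $b$. Let $\sigma\colon G\times[0,b]\to G\times[0,s]$ be the linear compression of the last coordinate. Then there is a $C_0$-Lipschitz map $\varphi\colon G\times[0,b]\to G\times[0,s]$ such that:
\begin{enumerate}
\item $\varphi=\sigma$ on the boundary, and $|\varphi-\sigma|\le C_0b$ everywhere.
\item Up to a null set, the domain is the union of two open sets. On the first, $|D\varphi|\le C_0/\mu$. The second is mapped into the boundary of $G\times[0,s]$.
\end{enumerate}
\end{lemma}

\begin{definition}
Let $\kappa\ge1$. A connection $\omega$ on a box is \emph{$\kappa$-admissible} if $\|\omega|_G\|_1\le C_0^k\kappa$ for every $k$ and every face $G$ of dimension $k$, including the box itself.
\end{definition}

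Allowing the bound to depend on the dimension of the face is what will keep constants from accumulating.

\begin{proposition}\label{wall}
Let $s\ge16$ and $C_0^n\kappa\le a\le s$. There is a number $b$, depending only on $s$ and $a$, with $s\le b\le sa^{n^2}E(s)$ and the following property.

Let $F$ be an $(n-1)$-dimensional box with all sides at least $b$. Let $\Theta$ be a flat connection on $F\times[0,s]$ with $\|\Theta\|_s\le a$, whose restrictions to the two ends are $\kappa$-admissible. Then the linear stretching of $\Theta$ to $F\times[0,b]$ is homotopic, relative to the ends, to a $\kappa$-admissible connection. The homotopy $H$ can be taken of length $b$, with $\|H\|_b\le aE(s)$.
\end{proposition}

\begin{proof}
Put $b_1:=s$, $a_1:=a$ and $\Theta_1:=\Theta$. Suppose that $\Theta_k$ is a flat connection on $F\times[0,b_k]$ with $\|\Theta_k\|_{b_k}\le a_k$, where $a_k\ge a$. Suppose also that it is $\kappa$-admissible on the ends and on all faces of dimension less than $k$.

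Let $G$ be a $(k-1)$-dimensional face of $F$, and put $B:=G\times[0,b_k]$. Then $\|\Theta_k|_{\partial B}\|_1\le C_0^{k-1}\kappa\le a_k$. Proposition~\ref{conversion} deforms $\Theta_k|_B$, relative to $\partial B$, to a connection $\Theta'$ with
\[ \|\Theta'\|_1\le\mu:=10\,a_kE(b_k). \]
Put $b_{k+1}:=\mu^nb_k$, and let $\sigma,\varphi\colon G\times[0,b_{k+1}]\to B$ be the maps of Lemma~\ref{snake}. By property (2),
\[ \|\varphi^*\Theta'\|_1\le\max\big(C_0,\;C_0\cdot C_0^{k-1}\kappa\big)=C_0^k\kappa. \]

By property (1), the straight-line homotopy from $\sigma$ to $\varphi$, run in time $b_{k+1}$, is $C$-Lipschitz and constant on the boundary. So there is a homotopy of length $b_{k+1}$, relative to the boundary, that goes from $\sigma^*\Theta_k$ through $\sigma^*\Theta'$ to $\varphi^*\Theta'$ and has $\|\cdot\|_{b_{k+1}}\le C\mu$.

Stretch $\Theta_k$ linearly to $F\times[0,b_{k+1}]$. This increases no norms. Perform the above homotopies on all faces $G\times[0,b_{k+1}]$, keep the ends fixed, and extend by Lemma~\ref{extension}. We obtain $\Theta_{k+1}$, with $a_{k+1}:=C\mu$.

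Take $b:=b_{n+1}$. Every $b_k$ is bounded by a fixed power of $s$. Hence every $\mu$ and every $a_k$ is at most $aE(s)$, and $b\le s(aE(s))^{n^2}$. Stretch and concatenate the $n$ homotopies, and rescale the time.
\end{proof}

\subsubsection{Stacking boxes}

Choose $\gamma>0$ and then $\varepsilon>0$ so small that
\begin{equation}\label{parameters}
(1+\gamma)^n\big(1-\tfrac1n\big)<1-\tfrac1{2n},\qquad (1+\gamma)\big(1-\tfrac1{2n}\big)<1,\qquad n^2\varepsilon<\gamma.
\end{equation}
Put
\[ r_i:=2^{\lfloor(1+\gamma)^i\rfloor},\qquad s_i:=r_i^{1-1/(2n)}. \]
For large $i$, the first inequality gives $s_i\ge r_{i+n}^{1-1/n}$. The second gives $s_{i+1}\le r_i$ for large $i$, and $\sum_is_{i+1}/r_i<\infty$.

Let $P_i\subset[0,r_{i+n}]^n$ be the box with a vertex at the origin whose sides are $r_i,\dots,r_{i+n-1}$, the side $r_j$ lying in the coordinate direction $j$ modulo $n$. Then $P_{i+1}$ is a row of $r_{i+n}/r_i$ translates of $P_i$. By a \emph{collapse} between boxes we mean a product of non-decreasing $1$-Lipschitz surjections between intervals.

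\begin{proposition}\label{stacking}
There is a $\kappa\ge1$ such that, for all large $i$, one can find:
\begin{enumerate}
\item a box $Q_i$ and a collapse $\pi_i\colon Q_i\to P_i$, with $\vol(Q_i)/\vol(P_i)$ bounded independently of $i$;
\item a $\kappa$-admissible flat connection $\omega^i$ on $Q_i$;
\item a homotopy $H^i$ of length $s_i$ from $\omega^i$ to $\pi_i^*\cR$, with $\|H^i\|_{s_i}\le s_i^\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start at a large index $i_0$ with $Q_{i_0}:=P_{i_0}$. On this box $\|\cR\|_{s_{i_0}}\le C$, by Lemma~\ref{reference}. Proposition~\ref{conversion} provides $\omega^{i_0}$ and $H^{i_0}$, with $\kappa=E(s_{i_0})$. If $i_0$ is large, then $C_0^n\kappa\le s_i^\varepsilon$ for all $i\ge i_0$. This is the only property of $\kappa$ that is used below.

Suppose that the data for $i$ are given. Write $P_{i+1}=\bigcup_jT_j(P_i)$, where the $T_j$ are the consecutive translations. Follow $H^i$ by the pullback under $\pi_i$ of the homotopy in Lemma~\ref{reference}, with $r=r_{i+n}$. This gives a homotopy $H^{i,j}$ on $Q_i$, of length $2s_i$, from $\omega^i$ to $(T_j\pi_i)^*\cR$, with $\|H^{i,j}\|_{s_i}\le s_i^\varepsilon$.

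Arrange copies of $(Q_i,\omega^i)$ in a row, one for each $j$, separated by walls $F\times[0,4s_i]$. On the first half of the wall between the copies $j$ and $j+1$, put the restriction of $H^{i,j}$ to the right face of $Q_i$. On the second half, put the reversed restriction of $H^{i,j+1}$ to the left face. The two agree in the middle, because $T_j\pi_i$ on the right face equals $T_{j+1}\pi_i$ on the left face. We obtain a flat connection on a box, together with a collapse $\pi$ of this box onto $P_{i+1}$ that flattens the walls.

This connection is homotopic to $\pi^*\cR$. Indeed, at each point it is given by some $H^{i,j}$ at some time $\tau\in[0,2s_i]$, where $\tau=0$ on the copies of $Q_i$. Replacing $\tau$ by $\max(\tau,\tau')$ for $\tau'\in[0,2s_i]$ defines a homotopy of length $2s_i$ with $\|\cdot\|_{s_i}\le Cs_i^\varepsilon$.

Now apply Proposition~\ref{wall} to every wall, with $s=4s_i$ and $a=s_i^\varepsilon$. The new thickness satisfies $b\le s_i^{1+n^2\varepsilon+o(1)}$. Since $s_{i+1}=s_i^{1+\gamma+o(1)}$, the last inequality in \eqref{parameters} gives
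\[ b+2s_i\le s_{i+1}\le r_i \]
for large $i$. In particular the sides of $F$ are at least $b$, as required.

Let $Q_{i+1}$ be the row with the thickened walls, and let $\pi_{i+1}$ and $\omega^{i+1}$ be the resulting collapse and connection. Every $k$-face of $Q_{i+1}$ is a union of $k$-faces of copies of $Q_i$ and of walls. Hence $\omega^{i+1}$ is $\kappa$-admissible, with the same $\kappa$.

The total homotopy from $\omega^{i+1}$ to $\pi_{i+1}^*\cR$ has length $b+2s_i$, and we prolong it by a constant homotopy to length $s_{i+1}$. It satisfies
\[ \|H^{i+1}\|_{s_{i+1}}\le s_i^\varepsilon E(s_i)\le s_{i+1}^\varepsilon. \]
Finally, the ratio of volumes has grown by a factor of at most $1+s_{i+1}/r_i$, and the product of these factors converges.
\end{proof}

\begin{theorem}\label{elliptic}
A closed simply connected $n$-manifold $M$ is elliptic if and only if there is an injective homomorphism of graded algebras $H^*(M;\R)\to\Lambda^*\R^n$.
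\end{theorem}

\begin{proof}
The existence of such a homomorphism for elliptic $M$ is proved in \cite{BGM}. We prove the converse.

For a flat connection $\omega$, let $\nu(\omega)$ be the $n$-form that multiplies the fundamental class $[M]\in W$ in $\omega_1$. It is closed, and $\nu(\omega_M)$ is cohomologous to the normalized volume form of $M$. By injectivity, $\nu(\cR)=c_0\,dx_1\wedge\dots\wedge dx_n$ with $c_0\ne0$. After composing the homomorphism with a reflection, we may assume that $c_0>0$.

The sides of $Q_i$ are at least $r_i$. Stokes' formula for $\nu(H^i)$ therefore gives
\[ \Big|\int_{Q_i}\nu(\omega^i)-c_0\vol(P_i)\Big|\le\frac{2n\,\vol(Q_i)}{r_i}\,s_i^{1+n\varepsilon}. \]
By \eqref{parameters}, the right side is $o(\vol(Q_i))$. So the mean of $\nu(\omega^i)$ over $Q_i$ is at least some $c>0$ for all large $i$.

Cut $Q_i$ into boxes with sides in $[r_i,2r_i]$, choose one on which the mean is at least $c$, and identify it linearly with $I^n$. We get a flat connection $\omega$ on $I^n$ with
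\[ \|\omega\|_1\le t:=2C_0^n\kappa r_i\qquad\text{and}\qquad\int_{I^n}\nu(\omega)\ge cr_i^n. \]
It is homotopic to zero. Theorem~\ref{shadow}, applied to a constant map, yields a $Ct$-Lipschitz map $g\colon I^n\to M$. The homotopy in that theorem has length $1/t$, so Stokes' formula shows that $\int g^*\vol$ and $\int\nu(\omega)$ differ by $O(t^{n-1})$. After rescaling, we have maps $g_i\colon[0,r_i]^n\to M$ with a common Lipschitz constant $L$, such that the mean of $g_i^*\vol$ is at least $c/2$.

It remains to find a single map on $\R^n$. The space $\mathcal F$ of $L$-Lipschitz maps $\R^n\to M$ is compact under locally uniform convergence, and $\R^n$ acts on it by translations. The function $J(f):=\int_{I^n}f^*\vol$ is continuous on $\mathcal F$, by Stokes' formula applied to short homotopies. Extend $g_i$ to $\R^n$ by nearest point projection, and average the Dirac measures at its translates by the vectors in $[0,r_i]^n$. A weak limit of these measures is translation invariant, and $J$ has mean at least $c/2$ with respect to it.

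By Wiener's ergodic theorem \cite{Wi}, there is an $f\in\mathcal F$ for which the means of $J$ over the translates of $f$ by $B_R$ converge to a limit that is at least $c/2$. These means differ from the mean of $f^*\vol$ over $B_R$ by $O(1/R)$. Hence $M$ is elliptic.
\end{proof}

\begin{example}\label{example}
Let $M^7$ be the pullback of the Hopf bundle $S^7\to S^4$ along a map $S^2\times S^2\to S^4$ of degree one. Its minimal Sullivan model has generators $a,b$ of degree two and $x,y,z$ of degree three, with
\[ dx=a^2,\qquad dy=b^2,\qquad dz=ab. \]
The Massey product $\langle a,a,b\rangle$ is represented by $bx-az$. It is nonzero and has no indeterminacy, so $M$ is not formal.

The cohomology has a basis consisting of $1$, $a$, $b$, the dual classes $a^\vee,b^\vee\in H^5$, and the class of the volume form. The assignment
\[ a\mapsto e_1\wedge e_2,\quad b\mapsto e_1\wedge e_3,\quad a^\vee\mapsto *(e_1\wedge e_2),\quad b^\vee\mapsto *(e_1\wedge e_3) \]
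defines an embedding in $\Lambda^*\R^7$. Therefore $M$ is elliptic.

On the other hand, a map $T^7\to M$ induces a morphism from the minimal model to $(\Lambda^*\R^7,0)$. This morphism kills the exact elements $ab$ and $a^2$, and with them the cocycle $abz-a^2y$ that spans $H^7(M;\R)$. So every map $T^7\to M$ has degree zero, and no map $\R^7\to M$ of positive asymptotic degree is periodic under a lattice.
\end{example}

\appendix

\section{Corrugating a thin box}\label{appendix}

We prove Lemma~\ref{snake} by folding a long thin box into a thicker one, one direction at a time. Foldings of this kind are standard; compare the snake maps of Guth \cite{Gu}. Constants in this appendix depend only on $n$.

\begin{lemma}\label{plane}
Let $\mu\ge10$ and $P\ge b>0$, and let $R:=[0,P]\times[0,b]$, with coordinates $(x,y)$. There are a closed strip $T\subset R$ that separates the bottom of $R$ from the top, a locally $C$-Lipschitz homeomorphism
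\[ \chi=(u,v)\colon T\to[0,\mu P]\times[0,b/\mu], \]
and a $C$-Lipschitz function $p\colon R\to[0,P]$ such that:
\begin{enumerate}
\item $v=0$ on the lower edge of $T$, and $v=b/\mu$ on the upper edge.
\item $p=u/\mu$ on $T$, and $p=x$ on $\partial R$.
\end{enumerate}
The boundary of $T$ is piecewise smooth.
\end{lemma}

\begin{proof}
Choose $w\in[b/(2\mu),b/\mu]$ so that $P/(4w)$ is an integer. Join the vertical segments $\{(2j+1)w\}\times[b/3,2b/3]$ by half circles of radius $w$, alternately above and below. The resulting curve has period $4w$ and meets the lines $x=0$ and $x=P$ orthogonally. Its length inside $R$ is comparable to $\mu P$.

Let $T$ be the part inside $R$ of the closed $w/2$-neighbourhood of this curve. Let $u$ be proportional to the arclength parameter of the nearest point on the curve, and let $v$ be an affine function of the signed distance, both with the stated ranges. Then $|u/\mu-x|\le Cw$ on $T$.

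Condition (2) defines $p$ consistently on $T\cup\partial R$. For two points of this set at distance at least $w/4$, the Lipschitz estimate follows from $|p-x|\le Cw$. Two closer points are joined inside $T\cup\partial R$ by a path of comparable length. So $p$ is $C$-Lipschitz. Extend it to $R$ with the same constant, and truncate its values to $[0,P]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{snake}]
We may assume that $s=1$. Let $0\le j\le\dim G$. For every $b\ge\mu^{j+1}$ and every box $G$ whose first $j$ sides are at least $b$, we construct a $C$-Lipschitz map $\varphi_j\colon G\times[0,b]\to G\times[0,1]$ such that:
\begin{itemize}
\item $\varphi_j$ sends each face to the corresponding face, equals $\sigma$ on $G\times\{0,b\}$, and satisfies $|\varphi_j-\sigma|\le Cb$.
\item There is a closed region with null boundary on which the first $j$ coordinates and the last coordinate of $\varphi_j$ have gradient at most $C/\mu$. Its complement is mapped into $G\times\{0,1\}$.
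\end{itemize}

Take $\varphi_0:=\sigma$. For the inductive step, use Lemma~\ref{plane} in the plane of the $j$th and the last coordinate, and leave the other coordinates unchanged. Let $G'$ be $G$ with its $j$th side multiplied by $\mu$. Then $\chi$ maps the part of $G\times[0,b]$ over $T$ onto $G'\times[0,b/\mu]$. On this part let $\varphi_j$ be the composition of $\chi$, the map $\varphi_{j-1}$ for $G'\times[0,b/\mu]$, and division of the $j$th coordinate by $\mu$.

Below $T$, let $\varphi_j$ replace the $j$th coordinate by $p$ and the last coordinate by $0$. Above $T$, let it replace them by $p$ and $1$. These definitions agree along the edges of $T$, because $\varphi_{j-1}=\sigma$ on the two ends. The listed properties follow from those of $\varphi_{j-1}$, $\chi$ and $p$.

For $j=\dim G$ we obtain a map $\psi$ with all the required properties, except that $\psi$ may differ from $\sigma$ on the lateral faces. To correct this, let $B:=G\times[0,b]$ and let $B'$ be the concentric box whose sides are shorter by $b/2$. Let $\iota\colon B\to B'$ be the affine identification, and put $\varphi:=\psi\circ\iota^{-1}$ on $B'$. On the shell between $\partial B'$ and $\partial B$ put
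\[ \varphi\big((1-\theta)\,\iota(x)+\theta x\big):=(1-\theta)\,\psi(x)+\theta\,\sigma(x),\qquad x\in\partial B,\ \theta\in I. \]
The shell has thickness $b/4$ and $|\psi-\sigma|\le Cb$, so $\varphi$ is $C$-Lipschitz and $|\varphi-\sigma|\le Cb$. Both $\psi$ and $\sigma$ preserve faces, so the shell is mapped into the boundary.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS}
C. Arias Abad and F. Sch\"atz, \emph{Holonomies for connections with values in $L_\infty$-algebras}, Homology Homotopy Appl. \textbf{16} (2014), 89--118.

\bibitem{BGM}
A. Berdnikov, L. Guth and F. Manin, \emph{Degrees of maps and multiscale geometry}, Forum Math. Pi \textbf{12} (2024), e2.

\bibitem{BM}
A. Berdnikov and F. Manin, \emph{Scalable spaces}, Invent. Math. \textbf{229} (2022), 1055--1100.

\bibitem{Chen}
K.T. Chen, \emph{Iterated path integrals}, Bull. Amer. Math. Soc. \textbf{83} (1977), 831--879.

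\bibitem{E}
R. Elliott, \emph{Iterated integrals in quantitative topology}, preprint (2020).

\bibitem{FHT}
Y. F\'elix, S. Halperin and J.-C. Thomas, \emph{Rational homotopy theory}, Graduate Texts in Mathematics \textbf{205}, Springer, 2001.

\bibitem{G1}
M. Gromov, \emph{Homotopical effects of dilatation}, J. Differential Geom. \textbf{13} (1978), 303--310.

\bibitem{G2}
M. Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Progress in Mathematics \textbf{152}, Birkh\"auser, 1999.

\bibitem{G3}
M. Gromov, \emph{Quantitative homotopy theory}, in Prospects in Mathematics (Princeton, 1996), Amer. Math. Soc., 1999, 45--49.

\bibitem{Gu}
L. Guth, \emph{Area-contracting maps between rectangles}, Ph.D. thesis, MIT, 2005.

\bibitem{H}
R. Hain, \emph{Iterated integrals and homotopy periods}, Mem. Amer. Math. Soc. \textbf{47} (1984), no. 291.

\bibitem{HS}
S. Halperin and J. Stasheff, \emph{Obstructions to homotopy equivalences}, Adv. Math. \textbf{32} (1979), 233--279.

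\bibitem{M}
F. Manin, \emph{Plato's cave and differential forms}, Geom. Topol. \textbf{23} (2019), 3141--3202.

\bibitem{MP}
F. Manin and E. Prywes, \emph{On elliptic and quasiregularly elliptic manifolds}, preprint (2024).

\bibitem{Q}
D. Quillen, \emph{Rational homotopy theory}, Ann. of Math. (2) \textbf{90} (1969), 205--295.

\bibitem{S}
D. Sullivan, \emph{Infinitesimal computations in topology}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{47} (1977), 269--331.

\bibitem{Wh}
H. Whitney, \emph{Geometric integration theory}, Princeton University Press, 1957.

\bibitem{Wi}
N. Wiener, \emph{The ergodic theorem}, Duke Math. J. \textbf{5} (1939), 1--18.

\end{thebibliography}

\end{document}
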